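\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newcommand{\E}{\mathbb{E}}
\newcommand{\cC}{\mathcal{C}}

\begin{document}
\title{List Edge Coloring with Polylogarithmically Many Spare Colors}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
{\small
We study list edge coloring, in which every edge of a graph with $n$ vertices and maximum degree $\Delta$ must receive a color from its own list. Vizing conjectured that lists of size $\Delta+1$ suffice for simple graphs. The best general bound known to us, due to Molloy and Reed, is $\Delta+O(\sqrt{\Delta}\log^4\Delta)$. We show that lists of size $\Delta+O(\log^3\Delta+\log n)$ suffice, so the number of spare colors is polylogarithmic in the size of the graph. For multigraphs of multiplicity $\mu$ the bound is $\Delta+O(\mu\log^3\Delta+\log n)$. The proof tracks one marginal per vertex and removes bipartite subgraphs whose edge weights have maximum entropy form, with one price per vertex. Its main step finds, in any symmetric doubly stochastic matrix with zero diagonal and small entries, a cut that small prices make almost exactly doubly stochastic. This step does not depend on $n$ and may have other uses.
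}
\end{abstract}

\section{Introduction}
An edge coloring is a timetable. Each edge is a meeting of two parties, each color is a time slot, and the meetings in one slot must form a matching. By Vizing's theorem \cite{vizing64}, $\Delta+1$ slots are enough for a simple graph of maximum degree $\Delta$. Now suppose that each meeting can be held only in certain slots. The {\it list chromatic index} $\chi'_\ell(G)$ is the least $k$ such that, whenever every edge $e$ is given a list $L_e$ of $k$ colors, the edges can be properly colored from their lists.

We consider the number of {\it spare colors}, $\chi'_\ell(G)-\Delta$. Vizing \cite{vizing76} conjectured that one spare color suffices for simple graphs, but the general upper bounds have stopped at about $\sqrt\Delta$. There are natural reasons for this. If each vertex retains an independent fraction $p$ of its colors, then an edge retains about $p^2\Delta$ colors, and the lists run out near $p=\Delta^{-1/2}$. If instead the graph is cut at random into bipartite pieces, then the degrees in a piece fluctuate by about $\sqrt\Delta$. The question we address is whether the square root can be replaced by a polylogarithmic term.

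\subsection{Previous Work}
Earlier results are of two kinds: a) exact results for special graphs, and b) asymptotic results for all graphs.

The central exact result is Galvin's theorem \cite{galvin} that $\chi'_\ell=\Delta$ for bipartite multigraphs. Borodin, Kostochka and Woodall \cite{bkw} extended it to lists of varying sizes and deduced that $\chi'_\ell\le 3\Delta/2$ for every multigraph.

For simple graphs, Kahn \cite{kahn96} proved that $o(\Delta)$ spare colors suffice. H\"aggkvist and Janssen \cite{hj} reduced this to $O(\Delta^{2/3}\sqrt{\log\Delta})$, and Molloy and Reed \cite{mr} to $O(\sqrt\Delta\log^4\Delta)$. To our knowledge, the last bound has not been improved even for general graphs with $n\le\Delta^{O(1)}$. For multigraphs, Kahn \cite{kahn00} showed that $\chi'_\ell$ is asymptotic to the chromatic index, using maximum entropy distributions on matchings. Bonamy, Delcourt, Lang and Postle \cite{bdlp} proved asymptotic results for lists of varying sizes by assigning weights to the colors in each list.

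A related use of marginals and prices appears in the work of Agrawal, Wang and Ye \cite{awy} on betting on permutations. They represent an exponentially large object by a small set of marginals. They then recover the object as a maximum entropy solution, which is the exponential of a sum of dual prices, and they bound those prices. Our edge weights have a similar form, with a much smaller set of marginals, one per vertex. The difficulty here is that the support of the solution, which is a cut, has to be chosen so that small prices exist.

Several ingredients are borrowed. Reductions to bipartite pieces were used by H\"aggkvist and Janssen \cite{hj}, and decompositions into nearly regular bipartite graphs appear in the study of $1$-factorizations \cite{fj}. Our rounding lemma is a standard variant of the Beck--Fiala argument \cite{bf}, and controlling prefixes by dyadic intervals is standard in discrepancy theory. Biasing random signs against the accumulated error is also the idea of the self-balancing walk of Alweiss, Liu and Sawhney \cite{als}.

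\subsection{Our Contribution}
We show that $O(\log^3 n)$ spare colors suffice for every simple graph on $n$ vertices. In more detail, we prove the following.
\begin{itemize}
\item A bipartite subgraph can be selected and colored from nothing more than a bound on its vertex marginals, at a cost of $O(\log^2\Delta)$ colors (Lemma \ref{lem:cut}).
\item Every symmetric doubly stochastic matrix with zero diagonal and small entries, all at most $\delta$, has a cut that small vertex prices make doubly stochastic up to an error of $\delta$ times logarithmic factors (Theorem \ref{thm:price}). A uniformly random cut can force an error of order $\sqrt\delta$.
\item Every multigraph of multiplicity $\mu$ satisfies $\chi'_\ell\le\Delta+O(\mu\log^3\Delta+\log n)$ (Theorem \ref{thm:main}). The list total chromatic number of a simple graph obeys the same bound with $\mu=1$ (Corollary \ref{cor:main}).
\end{itemize}
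The result has two limitations. It does not prove Vizing's conjecture, and it depends on $n$. It improves the Molloy--Reed bound exactly when $\log n=o(\sqrt\Delta\log^4\Delta)$. The term $\log n$ can be replaced by $\log N$, where $N$ is the largest number of different lists that share a color.

\section{Background}\label{sec:background}
This section fixes notation and states the tools we need. All multigraphs are finite and loopless. The {\it multiplicity} is the largest number of edges joining two vertices. Logarithms are natural unless a base is shown, and the constants in $O(\cdot)$ are absolute. For vectors, $\|x\|$ is the maximum norm, $\|x\|_2$ is the Euclidean norm, and $x\circ y$ is the entrywise product. For matrices, $\|A\|_F$ is the Frobenius norm.

\begin{definition}
Given lists $L_e$, the {\em load} of a vertex $v$ is $\sum_{e\ni v}1/|L_e|$.
\end{definition}
The load is the only marginal that we track. With lists of size $\Delta+s$, every load is at most $1-s/(\Delta+s)$.

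The first tool is the lemma behind Galvin's theorem \cite{galvin}.
\begin{lemma}\label{lem:galvin}
Suppose that each vertex $v$ of a bipartite multigraph orders its edges, and let $r_v(e)\in\{1,2,\dots\}$ be the position of $e$ at $v$. If $|L_e|\ge r_u(e)+r_v(e)-1$ for every edge $e=uv$, then the edges can be properly colored from their lists.
\end{lemma}
\begin{proof} See the appendix. \end{proof}

The second tool rounds a fractional choice while nearly preserving its marginals.
\begin{lemma}\label{lem:round}
Suppose that each of finitely many items has finitely many options, with values $x_o\ge0$ that sum to $1$ over the options of each item. Let $f_1,f_2,\dots$ be finitely many linear forms in $x$ with nonnegative coefficients, such that the coefficients of each variable sum to at most $t$ over all the forms. Then one option of positive value can be chosen for each item so that the indicator vector $X$ of the choice satisfies $f_i(X)\le f_i(x)+2t$ for all $i$.
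\end{lemma}
\begin{proof} See the appendix. \end{proof}

\paragraph{Probabilistic tools} We use four published results.
\begin{itemize}
\item {\it Hoeffding's inequality} \cite{blm}. A sum of $\ell$ independent $\{0,1\}$ variables differs from its mean by more than $\sqrt{t\ell}$ with probability at most $2e^{-2t}$.
\item {\it Bernstein's inequality} \cite{blm}. A sum of independent centered variables, bounded in absolute value by $B$ and of total variance at most $\nu$, exceeds $x$ in absolute value with probability at most $2\exp(-x^2/(2\nu+2Bx/3))$.
\item {\it The Hanson--Wright inequality} \cite[Theorem 1.1]{rv}, in the following special case. There is an absolute constant $c>0$ such that, if $\xi$ has independent centered coordinates in $[-2,2]$, then for every square matrix $A$ and every $\Lambda\ge1$,
\begin{equation}\label{eq:hw}
\Pr\big(|\xi^TA\xi-\E\,\xi^TA\xi|>\Lambda\|A\|_F\big)\le 2e^{-c\Lambda}.
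\end{equation}
\item {\it The Lov\'asz local lemma} \cite{as}. Suppose that each of finitely many events has probability at most $q$ and is mutually independent of all but $d$ of the others. If $eq(d+1)\le1$, then with positive probability none of them occurs.
\end{itemize}

\section{Coloring a Cut from Its Marginals}\label{sec:cut}
A sign vector $\sigma\in\{\pm1\}^V$ defines a cut, and an edge $uv$ {\it crosses} it if $\sigma_u\ne\sigma_v$. In this section we are given a weight $y_e$ on each crossing edge. We think of $y_e$ as the probability that $e$ takes any particular color of its list. An edge with $a_e$ colors is then colored with probability $a_ey_e$.

The next lemma turns these weights into an actual partial coloring. It asks for one constraint per vertex, with no separate constraint for each color.

\begin{lemma}\label{lem:cut}
Let $k\ge2$ and $m=\lceil\log_2k\rceil+1$, and let $H$ be a multigraph with a cut $\sigma$. Suppose that each edge $e$ has a list $A_e$ of size $a_e\in[k/10,k]$, a cost $c_e\in[0,2]$, and a weight $y_e\in[0,1/a_e]$ that is zero unless $e$ crosses the cut. Suppose also that
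\[
\sum_{e\ni v}y_e\le 1-\frac{80m^2}{k}\qquad\text{for all }v.
\]
Then there is a set $F$ of edges that can be properly colored from the lists $A_e$, such that
\begin{equation}\label{eq:cost}
\sum_{e\ni v,\ e\notin F}c_e\le\sum_{e\ni v}c_e(1-a_ey_e)+4m\qquad\text{for all }v.
\end{equation}
\end{lemma}
\begin{proof}
Give every edge an option ``wait'' of value $1-a_ey_e$. Give a crossing edge $e=uv$, with $\sigma_u=1$, the further options $r=1,\dots,a_e$, each of value $y_e$. Option $r$ gives $e$ the {\it ticket} $r$ at $u$ and the ticket $a_e+1-r$ at $v$.

We apply Lemma \ref{lem:round} to two families of forms. For each vertex $v$ and each dyadic interval $I\subseteq\{1,\dots,2^{m-1}\}$, one form counts the edges whose ticket at $v$ lies in $I$. Its fractional value is at most $|I|\sum_{e\ni v}y_e$. For each vertex $v$, one more form adds the costs of the waiting edges at $v$. A ticket lies in $m$ dyadic intervals, so the coefficients of each variable sum to at most $\max\{2m,4\}=2m$. The rounding therefore increases each form by at most $4m$.

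Let $F$ be the set of edges that do not wait. It is bipartite, and (\ref{eq:cost}) holds. Each vertex orders its edges in $F$ by ticket, breaking ties arbitrarily. The set $\{1,\dots,r\}$ is a disjoint union of at most $m$ dyadic intervals. Hence an edge with ticket $r$ at a vertex has position at most $r(1-80m^2/k)+4m^2$ there. The two tickets of $e=uv$ sum to $a_e+1\ge k/10$, so
\[
r_u(e)+r_v(e)\le(a_e+1)\Big(1-\frac{80m^2}{k}\Big)+8m^2\le a_e+1 .
\]
Lemma \ref{lem:galvin} now colors $F$.
\end{proof}

To avoid wasting colors, we must apply this lemma with weights that sum to almost exactly $1$ at every vertex. We construct such weights next.

\section{Pricing a Cut}\label{sec:price}
Throughout this section, $W$ is a symmetric doubly stochastic matrix indexed by a finite set $V$. It has zero diagonal, its entries are at most $\delta$, and each row has at most $D$ nonzero entries, where $D\ge2$. In particular,
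\begin{equation}\label{eq:rownorm}
\sum_v W_{uv}^2\le\delta\qquad\text{for all }u .
\end{equation}
We want a matrix that resembles $W$, is supported on a cut, and is still nearly doubly stochastic.

\subsection{Maximum entropy weights}
Fix a cut $\sigma$ and target row sums $d_u$. Among symmetric nonnegative matrices $Y$ supported on the crossing pairs with $W_{uv}>0$, consider the one of maximum entropy relative to $2W$:
\[
\begin{array}{ll}
\min & \sum_{\{u,v\}} Y_{uv}\big(\log (Y_{uv}/2W_{uv})-1\big)\\[2pt]
\text{s.t.} & \sum_v Y_{uv}=d_u\qquad\text{for all }u .
\end{array}
\]
If the optimum is positive on all these pairs, then the optimality conditions give
\begin{equation}\label{eq:form}
Y_{uv}=W_{uv}\,g_{uv},\qquad g_{uv}=(1-\sigma_u\sigma_v)\,e^{\phi_u+\phi_v},
\end{equation}
where the {\it price} $\phi_u$ is the multiplier of the constraint at $u$. As in \cite{awy}, the whole solution is described by its prices, and we work with them directly.

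For a random cut, no prices need be good enough. If $W$ is uniform on a clique, the two sides typically differ in size by a fraction of order $\sqrt\delta$. They have the same total weight, so some row sum is off by that order. We therefore choose the cut and the prices together. The theorem below also balances the cut against a second matrix $Z$, which will absorb the fluctuations in the list sizes.

\begin{theorem}\label{thm:price}
There is an absolute constant $C_0$ with the following property. Put
\[
\epsilon=\sqrt{C_0\,\delta\log D},\qquad T=\lceil\log_2\log(1/\epsilon)\rceil+1,
\]
and suppose that $\epsilon\le1/100$. Let $Z$ be any matrix with $|Z_{uv}|\le W_{uv}$ for all $u,v$. Then there are $\sigma\in\{\pm1\}^V$ and $\phi\in\mathbb R^V$ such that $\|\phi\|\le2\epsilon$, $\|Z\sigma\|\le4\epsilon$, and
\[
\Big|\sum_vW_{uv}\,g_{uv}-1\Big|\le 11\,T^2\epsilon^2\qquad\text{for all }u,
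\]
where $g$ is given by (\ref{eq:form}).
\end{theorem}

To see what is needed, write $\phi=\sigma\circ\chi$. Since $\sigma_u^2=1$,
\[
(1-\sigma_u\sigma_v)(1+\phi_u+\phi_v)=1-\sigma_u\sigma_v+\sigma_u\chi_u-\sigma_v\chi_u+\sigma_v\chi_v-\sigma_u\chi_v .
\]
Multiplying by $W_{uv}$ and summing over $v$ gives the linearized row sum
\begin{equation}\label{eq:linear}
1-\sigma_u\big(W\sigma-(I-W)\chi\big)_u-\chi_u(W\sigma)_u+\big(W(\sigma\circ\chi)\big)_u .
\end{equation}
Thus we need a small vector $\chi$ for which both $W\sigma-(I-W)\chi$ and $W(\sigma\circ\chi)$ are nearly of order $\epsilon^2$.

\subsection{Constructing the prices}
We start from random signs and correct them in $T$ stages. Each stage flips a small fraction of the signs, with a bias that cancels the error left by the previous stage. The flips create a new error, but it is much smaller.

For $a\in V$, let $M_a$ be the matrix with entries $(M_a)_{vu}=W_{au}W_{uv}$. It has zero diagonal. By (\ref{eq:rownorm}) and the triangle inequality, for all vectors $x,x'$,
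\begin{equation}\label{eq:M}
\|M_a\|_F\le\delta,\qquad \|M_ax\|_2\le\sqrt\delta\,\|x\|,\qquad \big(W(x\circ Wx')\big)_a=x'^TM_ax .
\end{equation}
The following lemma performs one stage.

\begin{lemma}\label{lem:stage}
The constant $C_0$ can be chosen so that the following holds. Let $p\in[\epsilon^2,1]$, let $\bar\sigma\in[-1,1]^V$ satisfy $1-\bar\sigma_v^2\le4p$ for all $v$, and let $\|\chi\|\le2\epsilon$. Then there is $\sigma'\in\{\pm1\}^V$ such that $\xi=\sigma'-\bar\sigma$ satisfies, for every $a\in V$,
\begin{enumerate}
\item[(i)] $|(W\xi)_a|\le\epsilon\sqrt p$ and $|(Z\xi)_a|\le\epsilon\sqrt p$;
\item[(ii)] $|(W(\xi\circ\chi))_a|\le3\epsilon^2$;
\item[(iii)] $\|M_a\xi\|_2\le2\epsilon\sqrt\delta$;
\item[(iv)] $|\xi^TM_a\bar\sigma|\le 2\epsilon\,\delta^{-1/2}\,\|M_a\bar\sigma\|_2$;
\item[(v)] $|\xi^TM_a\xi|\le\epsilon^2$.
\end{enumerate}
\end{lemma}
\begin{proof}
Choose the signs independently with mean $\bar\sigma$, and apply the local lemma. The estimates are in the appendix.
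\end{proof}

Let $p_t=\epsilon^{2-2^{1-t}}$, so that $p_0=1$, $p_1=\epsilon$ and $p_{t+1}=\epsilon\sqrt{p_t}$. Let $S_t=p_1+\dots+p_t$, with $S_0=0$. Since $\epsilon\le1/100$, we have $4\le T\le\epsilon^{-1/2}$. Hence
\begin{equation}\label{eq:p}
S_T\le\epsilon+T\epsilon^{3/2}\le2\epsilon,\qquad p_T=\epsilon^2\exp\big(2^{1-T}\log(1/\epsilon)\big)\le3\epsilon^2 .
\end{equation}

\paragraph{Algorithm}
Start with $\sigma^0=\chi^0=h^0=0$. For $t=0,\dots,T-1$:
\begin{enumerate}
\item Put $\bar\sigma=(1-p_t)(\sigma^t-h^t)$.
\item Apply Lemma \ref{lem:stage} to $p_t$, $\bar\sigma$ and $\chi^t$. Call the resulting sign vector $\sigma^{t+1}$, and let $\xi=\sigma^{t+1}-\bar\sigma$.
\item Put $h^{t+1}=W\xi$ and $\chi^{t+1}=(1-p_t)\chi^t+h^{t+1}$.
\end{enumerate}

\paragraph{Correctness}
The next lemma shows that every step is legal and records what it maintains.

\begin{lemma}\label{lem:inv}
The algorithm is well defined, and for $0\le t\le T$:
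\begin{enumerate}
\item[(a)] $W\sigma^t-(I-W)\chi^t=Wh^t$;
\item[(b)] $\|h^t\|\le\min\{p_t,\epsilon\}$, \ $\|\chi^t\|\le S_t$, \ and \ $\|Z\sigma^t\|+\|h^t\|\le2S_t$;
\item[(c)] $\|M_a\sigma^t\|_2\le3t\epsilon\sqrt\delta$ for all $a$;
\item[(d)] $\|W(\sigma^t\circ\chi^t)\|\le8tT\epsilon^2$.
\end{enumerate}
\end{lemma}
\begin{proof}
All four statements hold for $t=0$. Assume them for some $t<T$, and write $p=p_t$.

We first check the hypotheses of Lemma \ref{lem:stage}. By (b) and (\ref{eq:p}), $\|\chi^t\|\le2\epsilon$. If $t=0$, then $\bar\sigma=0$ and $p=1$. If $t\ge1$, then $\sigma^t$ is a sign vector and $\|h^t\|\le p$, so
\[
(1-p)^2\le|\bar\sigma_v|\le1-p^2 .
\]
In both cases $|\bar\sigma_v|\le1$ and $1-\bar\sigma_v^2\le4p$.

For (a), we have
\[
W\sigma^{t+1}=(1-p)(W\sigma^t-Wh^t)+h^{t+1}=(1-p)(I-W)\chi^t+h^{t+1}=(I-W)\chi^{t+1}+Wh^{t+1}.
\]

For (b), property (i) gives $\|h^{t+1}\|\le p_{t+1}\le\epsilon$, and so $\|\chi^{t+1}\|\le S_{t+1}$. It also gives
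\[
\|Z\sigma^{t+1}\|\le\|Z\sigma^t\|+\|h^t\|+p_{t+1}\le2S_t+p_{t+1}.
\]

For (c), the bounds (\ref{eq:M}) and $\|h^t\|\le\epsilon$ give
\begin{equation}\label{eq:Mbar}
\|M_a\bar\sigma\|_2\le(3t+1)\epsilon\sqrt\delta .
\end{equation}
Adding (iii) proves (c) for $t+1$.

For (d), expand $\sigma^{t+1}=\bar\sigma+\xi$ and $\chi^{t+1}=(1-p)\chi^t+W\xi$. By (\ref{eq:M}),
\begin{align*}
\big(W(\sigma^{t+1}\circ\chi^{t+1})\big)_a={}&(1-p)^2\big(W(\sigma^t\circ\chi^t)-W(h^t\circ\chi^t)\big)_a\\
&+(1-p)\big(W(\xi\circ\chi^t)\big)_a+\xi^TM_a\bar\sigma+\xi^TM_a\xi .
\end{align*}
In absolute value, the first term is at most $8tT\epsilon^2+2\epsilon^2$. The second is at most $3\epsilon^2$ by (ii). The third is at most $6T\epsilon^2$ by (iv) and (\ref{eq:Mbar}). The fourth is at most $\epsilon^2$ by (v). The total is at most $8tT\epsilon^2+(6+6T)\epsilon^2\le8(t+1)T\epsilon^2$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:price}]
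Take $\sigma=\sigma^T$, $\chi=\chi^T$ and $\phi=\sigma\circ\chi$. Lemma \ref{lem:inv}(b) and (\ref{eq:p}) give $\|\phi\|\le2\epsilon$ and $\|Z\sigma\|\le4\epsilon$. By (a),
\[
\|W\sigma-(I-W)\chi\|\le3\epsilon^2,\qquad\text{and hence}\qquad\|W\sigma\|\le5\epsilon .
\]
With (d), this shows that (\ref{eq:linear}) is within $(3+10+8T^2)\epsilon^2$ of $1$. Since $|e^x-1-x|\le x^2$ for $|x|\le1$, the true row sum is within $2(4\epsilon)^2$ of (\ref{eq:linear}). Finally, $45+8T^2\le11T^2$ because $T\ge4$.
\end{proof}

\section{Coloring the Whole Graph}\label{sec:whole}
Let $G$ be a multigraph with maximum degree $\Delta\ge2$ and multiplicity at most $\mu$. Suppose that each color belongs to at most $N\ge1$ different lists, where equal lists are counted once. Deleting edges preserves this property, and so does deleting a set of colors from all lists. Put
\[
\Gamma=\log\Delta,\qquad \Xi=\log(\Delta N),\qquad E=\mu\Gamma^2+\sqrt{\mu\Gamma\Xi}\, .
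\]

We color $G$ in rounds. Each round uses about one eighth of every list on the edges of one cut. If the lists have size about $k$ and the loads are at most $1-\eta$, then $\eta k$ measures the number of spare colors. We show that a round leaves this number almost unchanged.

\subsection{One round}

\begin{lemma}\label{lem:one}
There are absolute constants $C_1,C_2$ with the following property. Let
\[
C_1(\mu\Gamma^3+\Xi)\le k\le2\Delta,\qquad 0\le\eta\le3/5,\qquad\zeta=\sqrt{\Xi/k}.
\]
Let $H$ be a subgraph of $G$ with lists $L_e$ of sizes $\ell_e\in[0.9k,1.1k]$. Suppose that each color is in at most $N$ different lists and that all loads are at most $1-\eta$. Then there are a set $\cC$ of colors and a set $F$ of edges such that:
\begin{enumerate}
\item[(a)] $F$ can be properly colored from the lists $L_e\cap\cC$;
\item[(b)] $\frac78(1-C_2\zeta)\ell_e\le|L_e\setminus\cC|\le\frac78(1+C_2\zeta)\ell_e$ for all $e$;
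\item[(c)] in $H-F$ with the lists $L_e\setminus\cC$, all loads are at most $1-\frac87(1-C_2\zeta)\eta+C_2E/k$.
\end{enumerate}
\end{lemma}
\begin{proof}
We take $C_1$ large. This makes $\Delta$ large, and it makes $\zeta$ and $\mu\Gamma^2/k$ small. The constants in $O(\cdot)$ do not depend on $C_1$.

\medskip\noindent{\it Splitting the colors.}
Put each color into $\cC$ independently with probability $1/8$. By Hoeffding's inequality, a list of size $\ell$ has more than $\sqrt{\Xi\ell}$ colors too many or too few in $\cC$ with probability at most $2(\Delta N)^{-2}$. Each list meets at most $3\Delta N$ different lists. By the local lemma, we can choose $\cC$ so that this happens to no list.

Write $a_e=|L_e\cap\cC|$ and $b_e=\ell_e-a_e$. Then $|a_e/\ell_e-1/8|\le2\zeta$, which proves (b). It also gives
\begin{equation}\label{eq:ab}
0.12\le\frac{a_e}{\ell_e}\le0.13,\qquad\frac{a_e}{b_e}=\frac17+4\zeta z_e\quad\text{with }|z_e|\le1 .
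\end{equation}

\medskip\noindent{\it Equalizing the marginals.}
Let $\rho=1-\eta\ge2/5$ and $\omega_e=1/(\rho\ell_e)$. The weights $\omega_e$ sum to at most $1$ at each vertex. Take $\lceil k\rceil+1$ disjoint copies of $H$. Within each copy, let $W_{uv}$ be the sum of $\omega_e$ over the edges joining $u$ and $v$. Between any two copies of the same vertex $u$, let the entry of $W$ be $(1-\sum_{e\ni u}\omega_e)/\lceil k\rceil$. All other entries are zero.

The matrix $W$ is symmetric and doubly stochastic, with zero diagonal. Its entries are at most $\delta=3\mu/k$, and each row has at most $D=4\Delta$ nonzero entries. Identify $H$ with the first copy. On this copy let $Z_{uv}$ be the sum of $\omega_ez_e$ over the edges joining $u$ and $v$, and let $Z$ be zero elsewhere.

\medskip\noindent{\it Pricing the cut.}
Apply Theorem \ref{thm:price}. Here $\epsilon=O(\sqrt{\mu\Gamma/k})$, which is at most $1/100$. Also $1/\epsilon=O(\sqrt\Delta)$, so $T^2=O(\Gamma)$. We obtain a cut $\sigma$ and factors $g_{uv}\in[0,2.1]$ such that, for all $u$ and $v$,
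\begin{equation}\label{eq:g}
\Big|\sum_{v'}W_{uv'}g_{uv'}-1\Big|\le\tau,\qquad g_{uv}=1-\sigma_u\sigma_v+O(\epsilon),\qquad |(Z\sigma)_u|\le4\epsilon,
\end{equation}
where $\tau=11T^2\epsilon^2=O(\mu\Gamma^2/k)$.

Let $m=\lceil\log_2k\rceil+1$ and $\gamma=\tau+80m^2/k=O(\mu\Gamma^2/k)$. For an edge $e=uv$ of $H$, write $g_e=g_{uv}$ and set
\[
y_e=(1-\gamma)\,\omega_e\,g_e,\qquad c_e=k/b_e .
\]
We check the hypotheses of Lemma \ref{lem:cut} for the lists $L_e\cap\cC$. The weight $y_e$ is zero unless $e$ crosses the cut. By (\ref{eq:ab}), we have $k/10\le a_e\le k$, $c_e\le2$, and $a_ey_e\le0.13\cdot2.1/0.4<1$. By (\ref{eq:g}),
\[
\sum_{e\ni u}y_e\le(1-\gamma)(1+\tau)\le1-80m^2/k .
\]
Lemma \ref{lem:cut} therefore gives a set $F$ that satisfies (a).

\medskip\noindent{\it The new loads.}
Divide (\ref{eq:cost}) by $k$. The load of $u$ in $H-F$ is at most
\[
\frac{4m}{k}+\sum_{e\ni u}\frac{1-a_ey_e}{b_e}.
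\]
Since $a_e+b_e=\ell_e$,
\[
\frac{1-a_ey_e}{b_e}=\frac1{\ell_e}+\frac{a_e}{b_e}\Big(\frac1{\ell_e}-y_e\Big).
\]
By (\ref{eq:ab}), the sum of this quantity over $e\ni u$ equals $\Sigma_1+\Sigma_2$, where
\[
\Sigma_1=\sum_{e\ni u}\omega_e\Big(\frac87\rho-\frac17(1-\gamma)g_e\Big),\qquad
\Sigma_2=4\zeta\sum_{e\ni u}\omega_ez_e\big(\rho-(1-\gamma)g_e\big).
\]

The bracket in $\Sigma_1$ is positive for every pair of indices of $W$, because $\frac87\cdot\frac25>\frac{2.1}7$. Extending the sum to the whole row of $W$ can therefore only increase it. By (\ref{eq:g}),
\[
\Sigma_1\le\frac87\rho-\frac17(1-\gamma)(1-\tau)\le1-\frac87\eta+\gamma .
\]
For $e=uv$, the bracket in $\Sigma_2$ equals $\sigma_u\sigma_v+O(\eta+\gamma+\epsilon)$. Hence
\[
\Sigma_2=4\zeta\Big(\sigma_u(Z\sigma)_u+O(\eta+\gamma+\epsilon)\Big)=O(\zeta\eta+\gamma+\zeta\epsilon).
\]
Finally, $\zeta\epsilon=O(\sqrt{\mu\Gamma\Xi}/k)$, so each of $4m/k$, $\gamma$ and $\zeta\epsilon$ is $O(E/k)$. This proves (c).
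\end{proof}

\subsection{Repeating the rounds}
The lists shrink geometrically, while the number of spare colors stays nearly fixed. After $O(\log\Delta)$ rounds, the spare colors make up most of each list and a greedy coloring finishes the job.

\begin{theorem}\label{thm:main}
There is an absolute constant $C$ with the following property. Let $G$ be a multigraph with maximum degree $\Delta\ge2$ and multiplicity at most $\mu$. Suppose that each color belongs to at most $N$ different lists, and that every list has at least
\[
\Delta+C\big(\mu\log^3\Delta+\log(\Delta N)\big)
\]
colors. Then the edges of $G$ can be properly colored from their lists. In particular, if $G$ has $n$ vertices, then
\[
\chi'_\ell(G)\le\Delta+O(\mu\log^3\Delta+\log n).
\]
\end{theorem}
\begin{proof}
Let $s=\lceil C(\mu\Gamma^3+\Xi)\rceil$. An edge meets at most $2\Delta-2$ others, so greedy coloring succeeds if $s\ge\Delta$. Assume that $s<\Delta$. Shorten all lists to size $k_0=\Delta+s$, treating equal lists in the same way. All loads are then at most $1-s/k_0$.

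Define
\[
k_j=(7/8)^jk_0,\qquad\zeta_j=\sqrt{\Xi/k_j},\qquad s_0=s,\qquad s_{j+1}=s_j-C_2\zeta_js-C_2E .
\]
Let $J$ be the first index with $k_J<5s/6$. Then $J=O(\Gamma)$. The numbers $\zeta_j$ grow geometrically, so
\[
\sum_{j<J}\zeta_j=O\big(\sqrt{\Xi/s}\big)=O(C^{-1/2}).
\]
Also,
\[
JE=O\big(\mu\Gamma^3+\sqrt{\mu\Gamma^3\,\Xi}\big)=O(\mu\Gamma^3+\Xi)=O(s/C).
\]
We may therefore fix $C\ge2C_1$ so large that, for all $j\le J$,
\begin{equation}\label{eq:budget}
s_j\ge s/2,\qquad\prod_{i<j}(1-C_2\zeta_i)\ge0.9,\qquad\prod_{i<j}(1+C_2\zeta_i)\le1.1 .
\end{equation}

We maintain the following before round $j$: the uncolored edges have loads at most $1-s_j/k_j$, and their list sizes lie between $k_j$ times the two products in (\ref{eq:budget}). This is true for $j=0$.

Suppose that it holds for some $j\le J$ with $s_j/k_j\le3/5$. Then $k_j\ge5s/6$, so $j<J$ and Lemma \ref{lem:one} applies with $k=k_j$ and $\eta=s_j/k_j$. Color $F$, delete it, and remove $\cC$ from all lists. No later edge can conflict with $F$, since no later list meets $\cC$. Part (b) maintains the bounds on the list sizes. By part (c), the new loads are at most
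\[
1-\frac{(1-C_2\zeta_j)s_j-\frac78C_2E}{k_{j+1}}\le1-\frac{s_{j+1}}{k_{j+1}} .
\]

We thus reach an index $j\le J$ with $s_j/k_j>3/5$. All loads are now below $2/5$, and all lists have at most $1.1k_j$ colors. Every degree is therefore below $0.44k_j$. Each remaining edge meets fewer than $0.88k_j$ others and has at least $0.9k_j$ colors, so greedy coloring finishes.

For the last statement, there are at most $n\Delta$ edges, so we may take $N=n\Delta$.
\end{proof}

In a {\it total coloring}, vertices and edges are both colored, and adjacent or incident elements must differ. Let $\chi''_\ell$ denote the list version of the total chromatic number.

\begin{corollary}\label{cor:main}
Every simple graph with $n$ vertices and maximum degree $\Delta\ge2$ satisfies
\[
\chi'_\ell\le\Delta+O(\log^3\Delta+\log n)\qquad\text{and}\qquad\chi''_\ell\le\Delta+O(\log^3\Delta+\log n).
\]
\end{corollary}
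\begin{proof}
The first bound is Theorem \ref{thm:main} with $\mu=1$. For the second, color the vertices greedily, which needs only lists of size $\Delta+1$. Remove the colors of its two ends from the list of each edge, and apply the first bound.
\end{proof}

\section{Conclusion}
We showed that polylogarithmically many spare colors suffice for list edge coloring of simple graphs. The proof follows a single marginal at each vertex. It controls that marginal by choosing cuts on which maximum entropy weights need only small prices.

The size of the graph enters at just one point, where a common set of colors must split every list in nearly the same proportion. Can this step be made local, so that the term $\log n$ disappears? A second question concerns the factor $\log^3\Delta$. It arises from $O(\log\Delta)$ rounds that each lose $O(\log^2\Delta)$ colors. A constant number of spare colors would seem to require passing the error of one round on to the next.

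\appendix
\begin{center}{\bf APPENDIX}\end{center}

\paragraph{Proof of Lemma \ref{lem:galvin}}
The hypothesis says that $|L_e|$ exceeds the number of edges ahead of $e$ at its first end plus the number ahead of it at its second end. In particular, no list is empty.

Pick a color that occurs in some list, and consider the edges whose lists contain it. By the Gale--Shapley theorem \cite{gs}, which applies to bipartite multigraphs by letting proposals travel along edges, these edges contain a stable matching $M$. This means that each of them either lies in $M$ or has an edge of $M$ ahead of it at one of its ends.

Give the color to $M$, delete $M$, and remove the color from all lists. Every remaining edge that lost a color also lost an edge ahead of it, so the hypothesis still holds. The lemma follows by induction on the number of edges.

\paragraph{Proof of Lemma \ref{lem:round}}
Call a variable {\it floating} if its current value lies strictly between $0$ and $1$. Call a form {\it active} if its coefficients on floating variables sum to more than $2t$.

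Suppose that there are $q>0$ floating variables. Then fewer than $q/2$ forms are active. An item with a floating variable has at least two, so there are at most $q/2$ such items. Hence some nonzero direction, supported on the floating variables, preserves every active form and the total value of every item. Move in this direction until another variable reaches $0$ or $1$, and repeat.

The process ends with an integral choice. Variables of value $0$ never move. A form keeps its value while it is active, and it never becomes active again after it stops being so. From then on it can increase by at most the sum of its coefficients on the floating variables, which is at most $2t$.

\paragraph{Proof of Lemma \ref{lem:stage}}
Let $\Lambda=C_0\log D\ge1$, so that $\epsilon^2=\Lambda\delta$. Choose the signs $\sigma'_v$ independently with $\E\,\sigma'_v=\bar\sigma_v$. The coordinates of $\xi$ are independent and centered, and they lie in $[-2,2]$. Their variances are $1-\bar\sigma_v^2\le\min\{1,4p\}$. Fix $a\in V$.

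For (i), each of $(W\xi)_a$ and $(Z\xi)_a$ is a sum of independent centered terms bounded by $2\delta$. By (\ref{eq:rownorm}), the total variance is at most $4p\delta$. Since $\epsilon\le\sqrt p$, Bernstein's inequality shows that each exceeds $\epsilon\sqrt p$ in absolute value with probability at most
\[
2\exp\Big(-\frac{\epsilon^2p}{8p\delta+\frac43\delta\epsilon\sqrt p}\Big)\le2e^{-\Lambda/10}.
\]

For (ii)--(iv), let $B$ be any matrix. We have $\E\|B\xi\|_2^2\le\|B\|_F^2$ and $\|B^TB\|_F\le\|B\|_F^2$. Applying (\ref{eq:hw}) to $B^TB$ gives
\[
\Pr\big(\|B\xi\|_2>\sqrt{2\Lambda}\,\|B\|_F\big)\le2e^{-c\Lambda}.
\]
We use this three times.
\begin{itemize}
\item For (ii), let $B$ be the row vector $(W_{au}\chi_u)_u$. Then $\|B\|_F\le2\epsilon\sqrt\delta$, and so $\sqrt{2\Lambda}\,\|B\|_F\le3\epsilon^2$.
\item For (iii), let $B=M_a$. By (\ref{eq:M}), $\sqrt{2\Lambda}\,\|B\|_F\le2\epsilon\sqrt\delta$.
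\item For (iv), let $B=(M_a\bar\sigma)^T$, and note that $\sqrt{2\Lambda}\le2\epsilon\,\delta^{-1/2}$.
\end{itemize}

For (v), the matrix $M_a$ has zero diagonal, so $\E\,\xi^TM_a\xi=0$. By (\ref{eq:hw}) and (\ref{eq:M}), the probability that $|\xi^TM_a\xi|>\Lambda\delta=\epsilon^2$ is at most $2e^{-c\Lambda}$.

Let $\mathcal B_a$ be the event that one of (i)--(v) fails at $a$. We may assume that $c\le1/10$, and then $\Pr(\mathcal B_a)\le12e^{-c\Lambda}$. Consider the graph on $V$ whose edges are the pairs with $W_{uv}>0$. It has maximum degree at most $D$, and $\mathcal B_a$ depends only on the signs within distance $2$ of $a$. Hence $\mathcal B_a$ is mutually independent of all the events $\mathcal B_{a'}$ with $a'$ at distance more than $4$ from $a$. At most $(D+1)^4$ vertices, including $a$, are within distance $4$.

For a sufficiently large absolute constant $C_0$, we have $12e\,D^{-cC_0}(D+1)^4\le1$ for all $D\ge2$. The local lemma then gives a choice of $\sigma'$ for which no event $\mathcal B_a$ occurs.

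\end{document}
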